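\documentclass{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage{hyperref}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dv}{div}
\newcommand{\eps}{\varepsilon}
\newcommand{\gG}{\mathsf{G}}
\newcommand{\gH}{\mathsf{H}}
\newcommand{\gN}{\mathsf{N}}
\newcommand{\gL}{\mathsf{L}}
\newcommand{\gF}{\mathsf{F}}
\newcommand{\Step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2}\par\smallskip}

\begin{document}
\title{A short proof of the generalized Margulis Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

We give a short proof, within classical comparison geometry, of the following theorem. It was conjectured by Gromov and proved by Kapovitch and Wilking \cite{KW}.

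\begin{mainthm}[Generalized Margulis Lemma]\label{thm: margulis}
For every $n$ there exist $\eps(n)>0$ and $C(n)$ with the following property. If $p$ is a point of a complete Riemannian $n$-manifold and $\Ric>-(n-1)$ on $B_1(p)$, then the image of
\[
\pi_1\bigl(B_{\eps(n)}(p),p\bigr)\longrightarrow\pi_1\bigl(B_1(p),p\bigr)
\]
has a nilpotent subgroup of index at most $C(n)$ which admits a nilpotent basis of length at most $n$.
\end{mainthm}

Here a nilpotent basis of length $k$ is a list of generators $a_1,\dots,a_k$ with $[a_i,a_j]\in\langle a_1,\dots,a_{i-1}\rangle$ whenever $i<j$.

Under a lower sectional curvature bound, virtual nilpotency goes back to Fukaya and Yamaguchi \cite{FY}, and the index bound to Kapovitch, Petrunin and Tuschmann \cite{KPT}. The proof in \cite{KW} rests on the Cheeger--Colding theory of limit spaces, on a rescaling theorem, and on an induction over equivariant Gromov--Hausdorff limits which carries along sequences of diffeomorphisms. The extension to RCD spaces by Deng, Santos-Rodr\'iguez, Zamora and Zhao \cite{DSZZ} follows the same plan. A second approach uses the structure theorem for approximate groups of Breuillard, Green and Tao \cite{BGT}; see also \cite[Appendix A]{CMS}. It needs only a packing hypothesis, but it gives a nilpotent subgroup of bounded index only after a finite normal subgroup is divided out.

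The proof below uses no limit spaces, no splitting theorem and no approximate groups, and its constants are computable. Its geometric inputs are the Bishop--Gromov inequality, Laplacian comparison and Bochner's formula.

We measure an isometry by its median displacement. Call $(X,p,\Gamma)$ \emph{admissible} if $X$ is a complete connected $n$-manifold with $\Ric\ge-1$ on $B_{100}(p)$, and $\Gamma$ acts on $X$ freely and properly discontinuously by isometries. For $g\in\Gamma$ put $d_g(x)=d(x,gx)$ and
\[
\|g\|=\min\bigl\{r\ge 0\bigm| d_g\le r\text{ on at least half of the volume of }B_1(p)\bigr\}.
\]
If $g$ normalizes a subgroup $\gN$, then $\|g\|_{\gN}$ is the same quantity for the induced isometry of $X/\gN$. Two properties of this ``norm'' drive the argument.

\begin{mainthm}[Packing Theorem]\label{thm: packing}
Given $n$ and $\lambda\ge1$ there is an integer $P(\lambda)$ such that the following is true for all admissible $(X,p,\Gamma)$ and $0<r\le3$. If the elements of $S\subset\Gamma$ have norm at most $r$, and $\|g^{-1}h\|\ge r/\lambda$ for distinct $g,h\in S$, then $\#S\le P(\lambda)$.
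\end{mainthm}

\begin{mainthm}[Dimension Theorem]\label{thm: dimension}
There is $\Lambda=\Lambda(n)\ge1$ with the following property. Let $(X,p,\Gamma)$ be admissible, let $\gH_0\subset\dots\subset\gH_k$ be normal subgroups of $\Gamma$, and let $g_b\in\gH_b\setminus\gH_{b-1}$ for $1\le b\le k$. If the numbers $R_b=\|g_b\|_{\gH_{b-1}}$ satisfy $R_{b+1}\ge\Lambda R_b$ for $b<k$ and $R_k\le1/\Lambda$, then $k\le n$.
\end{mainthm}

Suppose that $\Gamma$ is generated by elements which barely move $p$. Conjugation by a short word changes norms only by a bounded factor. By the Packing Theorem, a nontrivial element of least norm therefore has boundedly many conjugates. We pass to its centralizer, divide by the element, and repeat. This builds a central series from the bottom up, and the Dimension Theorem limits its length. The scheme is an old one: it underlies the Bieberbach--Frobenius proof of Jordan's theorem and is used in \cite{Gr} and \cite{BGT}. What we add is that the median displacement makes it work under a Ricci bound.

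The main analytic statement is the Contraction Theorem~\ref{thm: contraction}. It says that when a typical point slides towards an invariant submanifold, displacements grow at most by a bounded factor. We apply it to an orbit, and to the diagonal in a product of two differently scaled copies of $X$. The idea of moving short loops by flows comes from \cite{KPT} and \cite{KW}, and the distortion of small balls along geodesics was first controlled by Colding and Naber \cite{CN}. Our proof of the Contraction Theorem is closest to the work of Bru\`e and Semola \cite{BS}, who combine a regularization due to Gigli and Mosconi \cite{GM} with flow estimates in the manner of Crippa and De Lellis \cite{CDL}. We assume no result of these papers. The special cases that we need are proved below.

\section*{Organization of the Paper}
\begin{enumerate}
\item[\ref{sec: pre}.] Prerequisites\hfill\pageref{sec: pre}
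\item[\ref{sec: reg}.] Regularization of distance functions\hfill\pageref{sec: reg}
\item[\ref{sec: contraction}.] The Contraction Theorem\hfill\pageref{sec: contraction}
\item[\ref{sec: median}.] The median displacement\hfill\pageref{sec: median}
\item[\ref{sec: packing}.] The Packing Theorem\hfill\pageref{sec: packing}
\item[\ref{sec: dimension}.] The Dimension Theorem\hfill\pageref{sec: dimension}
\item[\ref{sec: margulis}.] Margulis Lemma\hfill\pageref{sec: margulis}
\end{enumerate}

The analysis is confined to sections~\ref{sec: reg} and~\ref{sec: contraction}. The next three sections turn it into statements about the norm. Section~\ref{sec: margulis} is group theory. It uses only Theorems~\ref{thm: packing} and~\ref{thm: dimension} and Corollary~\ref{cor: norm}, and can be read first.

\section{Prerequisites}\label{sec: pre}

\subsection{Notations and conventions}
\begin{enumerate}
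\item[$\bullet$] The triple $(X,p,\Gamma)$ is always admissible. We write $B_R=B_R(p)$ and $\mu=\vol/\vol(B_1)$. Averages are denoted by $\fint$.
\item[$\bullet$] The letters $C$ and $c$ stand for positive constants which depend only on $n$ and may change from line to line. Further dependence is displayed, as in $C(\eps)$.
\item[$\bullet$] For $y$ outside the cut locus of $x$, the minimal geodesic from $x$ to $y$ is $\gamma_{xy}\colon[0,1]\to X$, and $\log_xy=\gamma_{xy}'(0)$. The remaining pairs form a null set, which we ignore.
\item[$\bullet$] $\lambda X$ is $X$ with all distances multiplied by $\lambda$.
\item[$\bullet$] Admissibility passes to subgroups, to quotients $(X/\gN,\bar p,\Gamma/\gN)$ by normal subgroups, and to $(\theta^{-1}X,o,\Gamma)$ for $o\in B_1$ and $\theta\le\frac12$. It also passes to products with the diagonal action, with $n$ replaced by $2n$.
\end{enumerate}

\subsection{Ricci curvature}
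We use the following standard consequences of the Bishop--Gromov inequality and its infinitesimal form \cite{Pe}. Let $0<s\le1$, and let $F\ge0$ be measurable.
\begin{enumerate}
\item[(V1)] A subset of $B_{20}$ of diameter at most $r$ can be split into at most $Cs^{-n}$ sets of diameter at most $sr$.
\item[(V2)] $B_1$ is covered by balls $B_s(o_i)$ with $o_i\in B_1$ and $\sum_i\mu(B_s(o_i))\le C$.
\item[(V3)] $\int_{B_R}\fint_{B_s(x)}F(z)\,dz\,dx\le C\int_{B_{R+1}}F$ for $R\le10$.
\item[(V4)] $\int_{B_r(x)}F(\gamma_{xz}(s))\,dz\le Cs^{-n}\int_{B_r(x)}F$ for $x\in B_{10}$ and $r\le2$.
\end{enumerate}
They imply the segment inequality of Cheeger and Colding \cite{CC} in the form
\begin{equation}\label{eq: segment}
\int_{B_9}\fint_{B_s(x)}F(\gamma_{xz}(t))\,dz\,dx\le C\int_{B_{11}}F\qquad\text{for all }t\in[0,1].
\end{equation}
Indeed, for $t\ge\frac12$ apply (V4) and then (V3). For $t\le\frac12$ first exchange $x$ and $z$, using that $B_s(x)$ and $B_s(z)$ have comparable volume.

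The next observation is taken from \cite{KW}.

\begin{lem}\label{lem: cover}
Let $\pi\colon X\to X/\gN$ be the projection for a subgroup $\gN\subset\Gamma$. If $x$ is uniformly distributed in $B_1$, then the law of $\pi x$ is at most $C$ times the uniform distribution on $B_1(\bar p)$.
\end{lem}

\begin{proof}
Let $m$ be the number of $g\in\gN$ with $d_g(p)<2$. Each point of $B_1(\bar p)$ has at most $m$ lifts in $B_1$ and at least $m$ lifts in $B_3$. The density in question is thus at most $m\vol B_1(\bar p)/\vol B_1\le\mu(B_3)$.
\end{proof}

\subsection{Contraction towards a submanifold}\label{sub: contraction}
Let $A\subset X$ be a properly embedded $\Gamma$-invariant submanifold which meets $B_3$. It will be an orbit or a diagonal. Put
\[
w=\tfrac12\,d(\cdot,A)^2 .
\]
The complement $\Omega$ of the cut locus of $A$ is open and has full measure, and $w$ is smooth on it. The flow $\phi_t=\phi_t^A$ of $-\nabla w$ is defined on $\Omega$ for $t\ge0$. It moves a point along its unique shortest connection to $A$ and multiplies its distance to $A$ by $e^{-t}$. Each $\phi_t$ is a diffeomorphism of $\Omega$ onto an open subset of $\Omega$. Trajectories starting in $B_3$ stay in $B_9$.

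By Laplacian comparison, $\Delta\,d(\cdot,z)^2\le C$ holds weakly on $B_{15}$ for all $z\in B_{35}$. Such a bound passes to infima, so $\Delta w\le C$ weakly on $B_{15}$. Consequently
\begin{equation}\label{eq: jacobian}
\text{the Jacobian of $\phi_t$ is at least $e^{-Ct}$ on $\Omega\cap B_3$.}
\end{equation}
For $Z\subset\Omega\cap B_3$ and $0<\delta\le\frac14$ this gives
\begin{equation}\label{eq: fill}
\mu\bigl(B_3\setminus\phi_\delta(Z)\bigr)\le\mu(B_3\setminus Z)+C\delta,
\end{equation}
because $\phi_\delta$ maps $Z\cap B_{3-6\delta}$ into $B_3$, and $\mu(B_3\setminus B_{3-6\delta})\le C\delta$ by Bishop--Gromov.

\section{Regularization of distance functions}\label{sec: reg}

Let $A$ be as in \ref{sub: contraction}. We change $w$ on a small set so that its Laplacian becomes bounded on both sides. Parts a) and b) of the lemma are a smooth version of the regularization in \cite{GM}.

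\begin{lem}[Regularization Lemma]\label{lem: reg}
For $0<\delta\le\frac14$ there is a $\Gamma$-invariant function $f$ of class $C^1\cap W^{2,2}_{\rm loc}$ on $\Gamma\cdot B_{15}$ such that
\begin{enumerate}
\item[a)] $f=w$ on the open set $\phi_\delta(\Omega)\cap B_{15}$,
\item[b)] $|\Delta f|\le C(\delta)$, and
\item[c)] $\int_{B_9}e_s^2\,d\mu\le C(\delta)$ for all $0<s\le1$, where
\begin{align*}
T(x,z)&=f(z)-f(x)-\langle\nabla f(x),\log_xz\rangle,\\
e_s(x)&=\frac1{s^2}\fint_{B_s(x)}\bigl(|T(x,z)|+|T(z,x)|\bigr)\,dz.
\end{align*}
\end{enumerate}
\end{lem}

\begin{proof}
We construct $f$ on $X/\Gamma$ and lift it. So for a) and b) we may assume that $\Gamma$ is trivial. Put $\lambda=e^{-\delta}$, and for $x\in B_{15}$ let
\[
v(x)=\sup_{z\in B_{25}}\Bigl(\lambda w(z)-\frac{\lambda}{2(1-\lambda)}\,d(x,z)^2\Bigr)\ge0 .
\]
The triangle inequality and $(a+b)^2\le a^2/\lambda+b^2/(1-\lambda)$ show that $v\le w$. If $x=\phi_\delta(z)$, then $z\in B_{25}$ and both inequalities are equalities, so $v(x)=w(x)$. By Laplacian comparison there is $D=C(\delta)$ such that $\Delta w\le D$ and $\Delta v\ge-D$ weakly on $B_{15}$.

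Let $f$ minimize the convex coercive functional
\[
\int_{B_{15}}\tfrac12|\nabla f|^2+2D\,|f-w|\qquad\text{on}\quad w+W^{1,2}_0(B_{15}).
\]
Then $\Delta f=2D\sigma$, where $|\sigma|\le1$ and $\sigma=\sign(f-w)$ wherever $f\ne w$. This is b). Interior elliptic regularity \cite[Chapter 9]{GT} gives $f\in W^{2,q}_{\rm loc}$ for all $q<\infty$, and hence $f\in C^1$.

Test the inequality $\Delta(f-w)\ge2D\sigma-D$ against $\psi=(f-w)^+$. Test the inequality $\Delta(v-f)\ge-D-2D\sigma$ against $\psi=(v-f)^+$, which lies in $W_0^{1,2}$ since $v\le w$. In both cases we obtain $-\int|\nabla\psi|^2\ge D\int\psi$, so $\psi=0$. Therefore $v\le f\le w$, which proves a) and shows that $|f|\le C$.

For c) we return to $X$. Multiply the identities
\begin{align*}
\dv(f\nabla f)&=|\nabla f|^2+f\Delta f,\\
\dv\bigl(\nabla_{\nabla f}\nabla f-\Delta f\,\nabla f\bigr)&=|\Hess f|^2-(\Delta f)^2+\Ric(\nabla f,\nabla f)
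\end{align*}
by $\eta^2$, where $\eta$ is Lipschitz with compact support in $B_{15}$. Integration by parts yields
\begin{align*}
\int\eta^2|\nabla f|^2&\le C\int\eta^2|f\Delta f|+|\nabla\eta|^2f^2,\\
\int\eta^2|\Hess f|^2&\le C\int\eta^2(\Delta f)^2+(\eta^2+|\nabla\eta|^2)|\nabla f|^2,
\end{align*}
first for smooth functions and then for $f$ by approximation. It follows that $\int_{B_{11}}|\Hess f|^2\,d\mu\le C(\delta)$.

For a smooth function, Taylor's formula gives
\[
|T(x,z)|+|T(z,x)|\le d(x,z)^2\int_0^1|\Hess f|(\gamma_{xz}(t))\,dt .
\]
By Cauchy--Schwarz and \eqref{eq: segment} this implies $\int_{B_9}e_s^2\le C\int_{B_{11}}|\Hess f|^2$. The last inequality survives approximation in $C^1\cap W^{2,2}$, and c) follows.
\end{proof}

As a first application, the first variation formula holds for most thin triangles with a uniform quadratic error.

\begin{cor}\label{cor: variation}
Let $\pi\colon X\to X/\Gamma$ be the projection, and let $0<r\le R\le\frac12$ and $\eps>0$. Choose $x\in B_1$ uniformly, and then choose $y\in B_r(x)$ and $q\in B_R(\pi x)$ uniformly and independently. With probability at least $1-\eps$,
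\[
\Bigl|\tfrac12d(\pi y,q)^2-\tfrac12d(\pi x,q)^2+\bigl\langle\pi_*\log_xy,\log_{\pi x}q\bigr\rangle\Bigr|\le C(\eps)\,r^2 .
\]
\end{cor}

\begin{proof}
Cover $B_1$ by balls $B_R(o)$ as in (V2). For $x\in B_R(o)$, the ball $B_R(\pi x)$ fills a definite fraction of $B_{2R}(\pi o)$. After replacing $\eps$ by $c\eps$, it is therefore enough to treat a fixed $q\in B_{2R}(\pi o)$, with $x$ uniform in $B_R(o)$. The inequality is scale invariant, so we may assume that $R=1$ and $o=p$.

Apply Lemma~\ref{lem: reg} to $A=\pi^{-1}(q)$. By \eqref{eq: fill} and (V3), both $x$ and $y$ lie in $\phi_\delta(\Omega)$ with probability at least $1-C\delta$. In that event the left hand side equals $|T(x,y)|$. The expectation of $|T(x,y)|$ is at most $C(\delta)r^2$ by c). Take $\delta=c\eps$ and apply Markov's inequality.
\end{proof}

\section{The Contraction Theorem}\label{sec: contraction}

\begin{thm}[Contraction Theorem]\label{thm: contraction}
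Let $A$ be as in \ref{sub: contraction} and let $\eps,t_0,r>0$. All points $x\in\Omega\cap B_3$ outside a set of $\mu$-measure at most $\eps$ have the following property: for every $g\in\Gamma$,
\[
d_g(x)\le r\quad\Longrightarrow\quad d_g(\phi_{t_0}(x))\le C(\eps,t_0)\,r .
\]
\end{thm}

The exceptional set may depend on $r$, but not on $g$. As in \cite{BS}, we differentiate an integral substitute for the distance. There it is the Green function. Here the overlap of two bump functions suffices.

\begin{proof}
By \eqref{eq: fill} we can fix $\delta=\delta(n,\eps)$ such that $E=\phi_\delta(\Omega)\cap B_3$ satisfies $\mu(B_3\setminus E)\le\eps/2$. Take $f$ from Lemma~\ref{lem: reg} and put $V=-\nabla f$. For $x\in E$ the curve $x_t=\phi_t(x)$ stays in $\phi_\delta(\Omega)\cap B_9$. Hence $x_t$ and all its translates $gx_t$ are integral curves of $V$.

\Step{1}{There is $\kappa=\kappa(n,\delta)>0$ such that for $x\in E$, $g\in\Gamma$, $s\le1$ and $0\le a<b$,
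\[
d_g(x_a)\le s/2\quad\text{and}\quad\int_a^b\bigl(1+e_s(x_t)\bigr)\,dt\le\kappa\qquad\Longrightarrow\qquad d_g(x_b)\le2s .
\]}

Put
\[
\chi_y(z)=\Bigl(1-\frac{d(y,z)^2}{s^2}\Bigr)^+,\qquad I_g(t)=\int_X\chi_{x_t}\chi_{gx_t},\qquad Q=\frac{I_g}{I_e},
\]
where $e\in\Gamma$ is the identity. We have $c\vol B_s(x_t)\le I_e(t)\le\vol B_s(x_t)$, and $0\le Q\le1$ by Cauchy--Schwarz. If $d_g(x_t)\le s/2$, then $\chi_{x_t}\chi_{gx_t}\ge\frac13$ on $B_{s/4}(x_t)$, so $Q(t)\ge c$. If $d_g(x_t)\ge2s$, then $Q(t)=0$. It is therefore enough to show that the Lipschitz function $Q$ satisfies
\begin{equation}\label{eq: Q}
|Q'(t)|\le C(\delta)\bigl(1+e_s(x_t)\bigr)\qquad\text{for almost all }t.
\end{equation}

Let $V$ act on the variable $z$. By the first variation formula, for almost every $z\in B_s(x_t)$,
\begin{align*}
(\partial_t+V)\chi_{x_t}(z)&=-\frac2{s^2}\Bigl(\langle\nabla f(x_t),\log_{x_t}z\rangle+\langle\nabla f(z),\log_zx_t\rangle\Bigr)\\
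&=\frac2{s^2}\bigl(T(x_t,z)+T(z,x_t)\bigr).
\end{align*}
Thus $\int|(\partial_t+V)\chi_{x_t}|\le2e_s(x_t)\vol B_s(x_t)$. Since $f$ is invariant, the integral is unchanged when $x_t$ is replaced by $gx_t$. Integration by parts gives
\[
I_g'(t)=\int(\partial_t+V)(\chi_{x_t}\chi_{gx_t})-\int\chi_{x_t}\chi_{gx_t}\,\Delta f .
\]
So $|I_g'(t)|\le\bigl(4e_s(x_t)+C(\delta)\bigr)\vol B_s(x_t)$ for every $g$, including the identity. This proves \eqref{eq: Q}.

\Step{2}{For most $x$, Step 1 can be iterated up to time $t_0$.}

Divide $[0,t_0]$ into consecutive intervals $J_0,\dots,J_{m-1}$ of length $t_0/m$, and put $s_j=2\cdot4^jr$. Suppose first that $4^mr\le1$. By Cauchy--Schwarz, \eqref{eq: jacobian} and Lemma~\ref{lem: reg}~c),
\[
\int_E\Bigl(\int_{J_j}\bigl(1+e_{s_j}(x_t)\bigr)\,dt\Bigr)^2d\mu(x)
\le\frac{t_0^2}{m^2}\,e^{Ct_0}\int_{B_9}(1+e_{s_j})^2\,d\mu\le\frac{C(\delta,t_0)}{m^2}.
\]
Hence the set of $x\in E$ for which the inner integral exceeds $\kappa$ for some $j$ has measure at most $C(\delta,t_0)/m$. Fix $m=m(n,\eps,t_0)$ so that this is at most $\eps/2$. For all other $x\in E$ we apply Step~1 on each interval in turn, and find that $d_g(x)\le r$ implies $d_g(x_{t_0})\le4^mr$.

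If $4^mr>1$ for this $m$, then $d_g(x)\le r$ trivially implies $d_g(x_{t_0})\le r+12\le13\cdot4^mr$.
\end{proof}

\section{The median displacement}\label{sec: median}

Contraction towards an orbit gives a Harnack inequality in measure.

\begin{lem}[Harnack Lemma]\label{lem: harnack}
Let $\Gamma$ be abelian, $\Sigma\subset\Gamma$ and $r,\eps>0$. Suppose that
\[
Z=\{x\in B_3\mid d_g(x)\le r\text{ for some }g\in\Sigma\}
\]
satisfies $\mu(Z)\ge\eps$. Then there is a single $g\in\Sigma$ with $d_g\le C(\eps)r$ on $B_3$ outside a set of measure at most $\eps$.
\end{lem}

\begin{proof}
Choose $\delta$ so that the term $C\delta$ in \eqref{eq: fill} is at most $\eps/2$, and define $t_0$ by $e^{-t_0}+e^{-\delta}=1$. For each $q\in B_3$ apply Theorem~\ref{thm: contraction} to the orbit $\Gamma q$, with $c\eps^2$ in place of $\eps$. By Fubini, some $x\in Z$ is nonexceptional for all $q\in B_3$ outside a set of measure $\eps/2$. Pick $g\in\Sigma$ with $d_g(x)\le r$. For these $q$,
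\[
d_g\bigl(\phi^{\Gamma q}_{t_0}(x)\bigr)\le C(\eps)r .
\]
Discard the null set of $q$ in the cut locus of $\Gamma x$. An element of $\Gamma$ carries the shortest geodesic from $x$ to $\Gamma q$ onto the shortest geodesic from $\Gamma x$ to $q$. By the choice of $t_0$, it takes $\phi^{\Gamma q}_{t_0}(x)$ to $\phi^{\Gamma x}_\delta(q)$. Since $\Gamma$ is abelian, $d_g$ is $\Gamma$-invariant. So $d_g\le C(\eps)r$ at all these points $\phi_\delta^{\Gamma x}(q)$, and by \eqref{eq: fill} they fill $B_3$ up to measure $\eps$.
\end{proof}

It is clear that $\|g^{-1}\|=\|g\|$, that $\|g\|>0$ for $g\ne e$, and that $\|g\|$ differs from $d_g(p)$ by at most $2$. In particular, only finitely many elements have norm below a given bound.

\begin{cor}\label{cor: norm}
There is $K=K(n)\ge2$ such that the following holds for $g,h\in\Gamma$ and subgroups $\gN\subset\Gamma$.
\begin{enumerate}
\item[a)] For every $\eps>0$ we have $\|g\|/C(\eps)\le d_g\le C(\eps)\|g\|$ on $B_3$ outside a set of measure at most $\eps$.
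\item[b)] $\|gh\|\le K\max\{\|g\|,\|h\|\}$. If $d_h(p)\le1$, then $\|hgh^{-1}\|\le K\|g\|$.
\item[c)] If $g$ normalizes $\gN$, then $\|g\|_{\gN}\le K\|g\|$.
\item[d)] If $\langle g,\gN\rangle$ is abelian, then some $g'\in g\gN$ satisfies $\|g'\|\le K\|g\|_{\gN}$.
\end{enumerate}
\end{cor}

\begin{proof}
\emph{a)} Assume $g\neq e$ and $\eps\le1$, and apply Lemma~\ref{lem: harnack} to $\langle g\rangle$ with $\Sigma=\{g\}$ and $\eps/2$. The choice $r=\|g\|$ gives the upper bound. The lemma also shows that $d_g\le r$ on a subset of $B_3$ of measure $\eps/2$ forces $\|g\|\le C(\eps)r$. This gives the lower bound.

\emph{b)} Combine a) with $d_{gh}\le d_g+d_h$, and with $d_{hgh^{-1}}(x)=d_g(h^{-1}x)$ and $h^{-1}B_1\subset B_3$.

\emph{c)} The displacement of $g$ on $X/\gN$ at the image of $x$ is $\bar d(x)=\min_{g'\in g\gN}d_{g'}(x)\le d_g(x)$. By Lemma~\ref{lem: cover}, this displacement is at most $\|g\|$ on a definite fraction of $B_1(\bar p)$. Now apply a) on $X/\gN$.

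\emph{d)} We may assume $g\notin\gN$. By a) on $X/\gN$ and Lemma~\ref{lem: cover}, we have $\bar d\le C\|g\|_{\gN}$ on at least half of $B_1$. Apply Lemma~\ref{lem: harnack} to $\langle g,\gN\rangle$ with $\Sigma=g\gN$ and $\eps=\frac12$.
\end{proof}

\section{The Packing Theorem}\label{sec: packing}

Contraction towards a diagonal gives a substitute for the convexity of displacement functions. It is essential that the constant below does not depend on $\theta$.

\begin{lem}[Convexity Lemma]\label{lem: convex}
Let $0<\theta\le\frac12$, $\sigma=\theta^2/(2+2\theta^2)$ and $r>0$. All pairs $(x,y)\in B_1\times B_1$ outside a set of $\mu\times\mu$-measure at most $\frac14$ have the following property: for every $g\in\Gamma$,
\[
d_g(x)\le\theta r\quad\text{and}\quad d_g(y)\le r\qquad\Longrightarrow\qquad d_g(\gamma_{xy}(\sigma))\le C\theta r .
\]
\end{lem}

\begin{proof}
For $o\in B_1$ consider $X'=(\theta^{-1}X)\times X$ with base point $(o,p)$ and the diagonal action of $\Gamma$. The diagonal $A\subset X'$ is invariant and meets the unit ball. The set $B_\theta(o)\times B_1$, with radii measured in $X$, lies between the balls of radius $1$ and $2$ about the base point of $X'$.

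The point of $A$ nearest to $(x,y)$ is $(u,u)$, where $u$ minimizes $\theta^{-2}d(x,u)^2+d(u,y)^2$. That is, $u=\gamma_{xy}(2\sigma)$. So the first component of $\phi^A_{\log2}(x,y)$ is $\gamma_{xy}(\sigma)$.

An element $g$ as in the statement displaces $(x,y)\in X'$ by at most $2r$. Theorem~\ref{thm: contraction} therefore gives $\theta^{-1}d_g(\gamma_{xy}(\sigma))\le C(\eps)r$ for all such $g$, except on a fraction $\eps$ of $B_\theta(o)\times B_1$. Sum over the cover in (V2), with $\eps=\eps(n)$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: packing}]
The set $S$ is finite. The parameter $\theta$ will be chosen at the end, and constants are independent of it unless it is displayed. By Corollary~\ref{cor: norm}~a) and Markov's inequality there is $C_0=C_0(n)$ such that
\[
S_x=\{g\in S\mid d_g(x)\le C_0r\}
\]
contains at least $\frac{19}{20}$ of $S$, for all $x\in B_1$ outside a set of measure $\frac18$. Let $W\subset B_1\times B_1$ consist of the pairs which satisfy $\#(S_x\cap S_y)\ge\frac9{10}\#S$ and have the property of Lemma~\ref{lem: convex} with $2C_0r$ in place of $r$. Then $W$ has measure at least $\frac12$.

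\Step{1}{There are a set $F\subset B_1$ with $\#F\le C(\theta)$ and a set $Z\subset B_2$ with $\mu(Z)\ge c$ such that every $z\in Z$ equals $\gamma_{xy}(\sigma)$ for some $(x,y)\in W$ with $x\in F$.}

Choose $(x,y)\in B_1\times B_1$ uniformly and put $z=\gamma_{xy}(\sigma)\in B_2$. By (V4) centered at $y$, the law of $z$ is at most $C\mu$, since $1-\sigma\ge\frac12$. By (V4) centered at $x$, the law of $(x,z)$ is at most $C(\theta)\,\mu\times\mu$.

Let $W_z\subset B_1$ be the set of those $x$ for which $(x,z)$ arises in this way from a pair in $W$. The probability that $(x,y)\in W$ and $\mu(W_z)<\kappa$ is at most $C(\theta)\kappa$. Fix $\kappa=\kappa(n,\theta)>0$ so that this is at most $\frac14$. Then $z$ lies in $Z'=\{z\mid\mu(W_z)\ge\kappa\}$ with probability at least $\frac14$. Hence $\mu(Z')\ge c$.

Choose $m$ with $(1-\kappa)^m\le\frac12$. For each $z\in Z'$, a set of $m$ independent uniform points of $B_1$ meets $W_z$ with probability at least $\frac12$. So some such set $F$ meets $W_z$ for all $z$ in a subset $Z\subset Z'$ with $\mu(Z)\ge\frac12\mu(Z')$.

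\Step{2}{If $\#S\ge C(\theta)$, then $\|g^{-1}h\|\le C\theta r$ for two distinct $g,h\in S$.}

For $x\in F$, the points $gx$ with $g\in S_x$ form a subset of $B_{20}$ of diameter at most $2C_0r$. By (V1) we can split $S_x$ into at most $C(\theta)$ classes, within each of which $d(gx,hx)\le2\theta C_0r$. Regard $S\setminus S_x$ as one more class. The common refinement of these partitions of $S$, for all $x\in F$, has $M\le C(\theta)$ classes. Suppose that $\#S\ge10M$. Pairing off elements within each class, we obtain at least $\frac9{20}\#S$ disjoint pairs $\{g,h\}$.

Let $z\in Z$ and take $(x,y)$ from Step~1. At most $\frac1{10}\#S$ of our pairs fail to lie in $S_x\cap S_y$. For each of the others,
\[
d_{g^{-1}h}(x)=d(gx,hx)\le2\theta C_0r\qquad\text{and}\qquad d_{g^{-1}h}(y)\le2C_0r,
\]
and therefore $d_{g^{-1}h}(z)\le C\theta r$. So at every $z\in Z$ this inequality holds for more than half of the pairs. Consequently one pair satisfies it on at least half of $Z$. Since $\mu(Z)\ge c$, Corollary~\ref{cor: norm}~a) gives $\|g^{-1}h\|\le C\theta r$.

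\medskip
The theorem follows on choosing $\theta$ so that $C\theta<1/\lambda$.
\end{proof}

\section{The Dimension Theorem}\label{sec: dimension}

The elements $g_b$ will determine almost orthogonal vectors in a single tangent space of $X$, somewhat like the strainers of \cite{BGP}. This takes the place of the induction on the dimension of limit spaces in \cite{FY} and \cite{KW}.

\begin{proof}[Proof of Theorem~\ref{thm: dimension}]
Suppose that $k>n$. We may assume $k=n+1$. Choose $x\in B_1$ uniformly and let $x_b$ be its image in $X_b=X/\gH_{b-1}$. By Corollary~\ref{cor: norm}~a) on $X_b$ and Lemma~\ref{lem: cover}, there is $L=L(n)\ge1$ such that with probability at least $\frac12$,
\begin{equation}\label{eq: typical}
R_b/L\le d(x_b,g_bx_b)\le LR_b\qquad\text{for all }b.
\end{equation}
We take $\Lambda\ge4L$, so that $2LR_b\le\frac12$. Given $x$, choose points $y_b\in B_{2LR_b}(x_b)\subset X_b$ uniformly and independently, and let $v_b\in T_xX$ be the lift of $\log_{x_b}y_b$. Put $\eta=\frac1{10n}$. By Bishop--Gromov, with probability at least $c_0=c_0(n)>0$ we have both \eqref{eq: typical} and
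\begin{equation}\label{eq: near}
d(y_b,g_bx_b)\le\eta R_b/L\qquad\text{for all }b.
\end{equation}

For $a<b$ apply Corollary~\ref{cor: variation} to the covering $\pi\colon X_a\to X_b$, with $r=2LR_a$ and $R=2LR_b$. In view of Lemma~\ref{lem: cover}, with probability greater than $1-c_0$ we have
\begin{equation}\label{eq: variation}
\Bigl|\tfrac12d(\pi y_a,y_b)^2-\tfrac12|v_b|^2+\langle v_a,v_b\rangle\Bigr|\le CR_a^2\qquad\text{for all }a<b.
\end{equation}
Fix points for which \eqref{eq: typical}, \eqref{eq: near} and \eqref{eq: variation} all hold. Then $|v_b|\ge R_b/2L$ for all $b$. So the right hand side of \eqref{eq: variation} is at most $C\Lambda^{-1}|v_a||v_b|$.

Since $g_a\in\gH_{b-1}$, we have $\pi(g_ax_a)=x_b$. Hence
\[
d(\pi y_a,x_b)\le\eta R_a/L\le\min\{2\eta|v_a|,|v_b|\}.
\]
As $d(x_b,y_b)=|v_b|$, the triangle inequality gives $\bigl|\tfrac12d(\pi y_a,y_b)^2-\tfrac12|v_b|^2\bigr|\le4\eta|v_a||v_b|$. Altogether,
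\[
|\langle v_a,v_b\rangle|\le\bigl(4\eta+C\Lambda^{-1}\bigr)|v_a||v_b|<\tfrac1n|v_a||v_b|
\]
once $\Lambda=\Lambda(n)$ is large. The Gram matrix of the $n+1$ unit vectors $v_b/|v_b|$ is then strictly diagonally dominant. So they are linearly independent in $T_xX$, which is impossible.
\end{proof}

\section{Margulis Lemma}\label{sec: margulis}

\begin{thm}\label{thm: action}
There is $\eps_0=\eps_0(n)>0$ with the following property. If $(X,p,\Gamma)$ is admissible and $\Gamma$ is generated by elements $g$ with $d_g(p)\le\eps_0$, then $\Gamma$ has a nilpotent subgroup of index at most $C(n)$ with a nilpotent basis of length at most $n$.
\end{thm}

\begin{proof}
Take $P$, $\Lambda$ and $K$ from Theorems~\ref{thm: packing} and~\ref{thm: dimension} and Corollary~\ref{cor: norm}. We may assume that $P$ is nondecreasing. Define
\begin{gather*}
M_1=1,\qquad J_b=M_1+\dots+M_b,\qquad M_{b+1}=P(\Lambda K^{2J_b}),\\
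J=J_{n+1},\qquad\rho=\frac1{\Lambda K^{2J}},\qquad I=P(K)^JP(3/\rho),\qquad\eps_0=\frac1{2I}.
\end{gather*}

We use a standard counting fact. If a subgroup has index greater than $m$, then the words of length at most $m$ in any symmetric generating set represent more than $m$ of its left cosets. Indeed, the set of cosets represented grows with the length until it contains all of them. This has the following consequence.
\begin{enumerate}
\item[$(*)$] Let $\gG'\subset\gG\subset\Gamma$ be subgroups with $[\gG:\gG']>m$ and $m\,[\Gamma:\gG]\le I$. Then $\gG$ contains $m+1$ elements which move $p$ by at most $1$ and lie in distinct left cosets of $\gG'$.
\end{enumerate}
To see this, note that words of length at most $I$ in the generators of $\Gamma$ represent more than $m\,[\Gamma:\gG]$ cosets of $\gG'$. So representatives $u_0,\dots,u_m$ of $m+1$ of these lie in one left coset of $\gG$. The elements $u_0^{-1}u_i$ are as required.

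\Step{1}{A central series in a subgroup of bounded index.}

Put $\gG_0=\Gamma$ and $\gN_0=\{e\}$. Suppose that $j\le J$, that $\gN_{j-1}\lhd\gG_{j-1}$ has been defined, and that $\gG_{j-1}\setminus\gN_{j-1}$ contains an element of norm at most $\rho$. Choose $h_j\in\gG_{j-1}\setminus\gN_{j-1}$ of least norm $\rho_j$, and put
\[
\gN_j=\langle\gN_{j-1},h_j\rangle,\qquad\gG_j=\{g\in\gG_{j-1}\mid[g,h_j]\in\gN_{j-1}\}.
\]
Then $\gN_j/\gN_{j-1}$ is a central subgroup of $\gG_j/\gN_{j-1}$, so $\gN_j\lhd\gG_j$. The construction ends after some number $\ell\le J$ of steps. The sets $\gG_j\setminus\gN_j$ decrease, so $\rho_1\le\dots\le\rho_\ell\le\rho$.

We claim that $[\gG_{j-1}:\gG_j]\le P(K)$ for all $j$. At the first $j$ for which this fails, $(*)$ provides $P(K)+1$ elements $u\in\gG_{j-1}$ with $d_u(p)\le1$ whose conjugates $uh_ju^{-1}$ are distinct modulo $\gN_{j-1}$. These conjugates have norm at most $K\rho_j$ by Corollary~\ref{cor: norm}~b). By the choice of $h_j$, any two of them satisfy $\|g^{-1}h\|\ge\rho_j$. This contradicts the Packing Theorem.

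Put $\gG=\gG_\ell$. Then $[\Gamma:\gG]\le P(K)^J$, each $\gN_j$ is normal in $\gG$, and $\gN_j/\gN_{j-1}$ is a nontrivial cyclic central subgroup of $\gG/\gN_{j-1}$.

\medskip
We now group the steps into blocks. Put $j_0=0$ and $\gH_0=\{e\}$. For $b=1,\dots,n+1$, let $j_b\in(j_{b-1},\ell]$ be the least index with $[\gN_{j_b}:\gH_{b-1}]>M_b$, as long as there is one, and put $\gH_b=\gN_{j_b}$. Let $k$ be the number of blocks obtained. Every step at least doubles the index. Hence $j_b\le J_b$ for $b\le k$, and $k=n+1$ if $\ell=J$.

\Step{2}{We have $k\le n$, and $\gH_k$ has bounded index in $\Gamma$.}

We shall find $g_b\in\gH_b\setminus\gH_{b-1}$ such that the numbers $R_b=\|g_b\|_{\gH_{b-1}}$ satisfy
\begin{equation}\label{eq: gaps}
R_b\le K^{J_b}\rho_{j_b}\quad(b\le k),\qquad R_{b+1}\ge\Lambda K^{J_b}\rho_{j_b}\quad(b<k).
\end{equation}
If $k\ge1$, take $g_1=h_1$. For $1\le b<k$, the counting fact gives $M_{b+1}+1$ words of length at most $M_{b+1}$ in $h_1^{\pm1},\dots,h_{j_{b+1}}^{\pm1}$ which are distinct modulo $\gH_b$. By Corollary~\ref{cor: norm}~b) and c), each of these words $g$ satisfies $\|g\|_{\gH_b}\le K^{M_{b+1}}\rho_{j_{b+1}}$.

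Suppose that all of them satisfy $\|g\|_{\gH_b}<\Lambda K^{J_b}\rho_{j_b}$. Apply Corollary~\ref{cor: norm}~d) on $X/\gN_{j-1}$ to the central subgroup $\gN_j/\gN_{j-1}$, successively for $j=j_b,\dots,1$. This replaces each word $g$ by an element of $g\gH_b$ of norm at most $\Lambda K^{2J_b}\rho_{j_b}\le1$. These elements of $\gG$ are distinct modulo $\gH_b$, and every element of $\gG\setminus\gH_b$ has norm at least $\rho_{j_b}$. By the Packing Theorem there are at most $M_{b+1}$ of them, a contradiction. So one of the words can serve as $g_{b+1}$ in \eqref{eq: gaps}.

Since $K^J\rho\le1/\Lambda$, the Dimension Theorem applies to $(X,p,\gG)$ and gives $k\le n$. In particular $[\gN_\ell:\gH_k]\le M_{k+1}$ and $\ell<J$. Thus the construction in Step~1 ended because all elements of $\gG\setminus\gN_\ell$ have norm greater than $\rho$. Elements which move $p$ by at most $1$ have norm at most $3$, so $(*)$ and the Packing Theorem give $[\gG:\gN_\ell]\le P(3/\rho)$. Altogether $[\Gamma:\gH_k]\le IJ$.

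\Step{3}{Each block contributes one element of a nilpotent basis.}

We construct $a_1,\dots,a_k$ such that $\gL_b=\langle a_1,\dots,a_b\rangle$ is a subgroup of $\gH_b$ of index at most $C$, and $[\gG,a_b]\subset\gL_{b-1}$. Then each $\gL_b$ is normal in $\gG$. We start with $\gL_0=\{e\}$.

Given $\gL_{b-1}$, we compute in $\gG/\gL_{b-1}$. By the minimality of $j_b$, the normal subgroup $\gF=\gN_{j_b-1}/\gL_{b-1}$ has order $m\le M_b\,[\gH_{b-1}:\gL_{b-1}]$. The element $h=h_{j_b}^{m!}$ centralizes $\gF$ and is central modulo $\gF$. So for $g\in\gG$ we have $ghg^{-1}=hz$ with $z\in\gF$, and
\[
gh^mg^{-1}=h^mz^m=h^m .
\]
Hence $a_b=h_{j_b}^{m\cdot m!}$ is central in $\gG$ modulo $\gL_{b-1}$. Every element of $\gH_b/\gL_{b-1}$ is an element of $\gF$ times a power of $h_{j_b}$, so $[\gH_b:\gL_b]\le m^2\,m!$.

The group $\gL_k$ is nilpotent, its index in $\Gamma$ is bounded in terms of $n$, and $a_1,\dots,a_k$ is a nilpotent basis of length $k\le n$.
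\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: margulis}]
Choose a smooth proper function $\psi$ on the manifold $B_1(p)$ which vanishes on $B_{1/2}(p)$, and add $d\psi^2$ to the metric. The new metric on $B_1(p)$ is complete, and the ball $B_{1/2}(p)$ is unchanged. Let $X$ be the universal cover of $B_1(p)$ with this metric, with distances multiplied by $200n$, and let $\tilde p$ be a lift of $p$. Put $\eps(n)=\eps_0/(600n)$ and let $\Gamma$ be the image of $\pi_1(B_{\eps(n)}(p),p)$, acting by deck transformations. Then $(X,\tilde p,\Gamma)$ is admissible.

Subdivide a loop in $B_{\eps(n)}(p)$ finely and join the division points to $p$ by minimal geodesics. This shows that $\Gamma$ is generated by loops of length at most $3\eps(n)$. They move $\tilde p\in X$ by at most $\eps_0$, so Theorem~\ref{thm: action} applies.
\end{proof}

\section*{Final Remarks}

Bochner's formula enters only in Lemma~\ref{lem: reg}~c). The existence and elliptic regularity of the minimizer in that lemma are used qualitatively and contribute no constants. Hence $\eps(n)$ and $C(n)$ can be computed from the proof, whereas \cite{KW} obtains them from contradicting sequences. The resulting values are very poor, since section~\ref{sec: margulis} iterates the function $P$ about $n$ times.

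\begin{problem}
Find bounds of realistic size for $P(\lambda)$, and for the constants in Theorem~\ref{thm: margulis}, as functions of $n$.
\end{problem}

\end{document}
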